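# Asymptotically optimal oriented and pushable colourings of bounded-degree graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since 1997, the largest oriented chromatic number of a graph of maximum degree $\Delta$ has been known only to lie between $2^{\Delta/2}$ and $O(\Delta^22^\Delta)$. We prove that it is $(1+o(1))2^{\Delta/2}$, and that the largest pushable chromatic number is $(1+o(1))2^{\Delta/2-1}$. The same formulas hold for 2-edge-coloured graphs and signed graphs, respectively.

## 1. Introduction

The *oriented chromatic number* $\chi_o$ of an oriented graph is the least order of a tournament to which it has a homomorphism. *Pushing* a vertex reverses all arcs at that vertex. The *pushable chromatic number* $\chi_p$ is the least value of $\chi_o$ obtainable by pushing vertices. It was introduced by Klostermeyer and MacGillivray [11], who showed that $\chi_p\le\chi_o\le2\chi_p$. For an undirected graph, or a class of them, one takes the maximum over all orientations. Let $\mathcal G_\Delta$ be the class of finite graphs of maximum degree at most $\Delta$.

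### Previous results

Kostochka, Sopena and Zhu [12] proved that
$$2^{\Delta/2}\le\chi_o(\mathcal G_\Delta)\le 2\Delta^22^\Delta .$$
For connected graphs and $\Delta\ge29$, Bensmail, Das, Nandi, Pierron, Paul, Sen and Sopena [4] placed the maximum of $\chi_p$ between $2^{\Delta/2-1}$ and $(\Delta-3)(\Delta-1)2^{\Delta-1}+2$.

The best general upper bound on $\chi_o$ was $(2\ln2+o(1))\Delta^22^\Delta$, with half that constant for connected graphs. It is due to Clow and Stacho [6]; see [5] for a recent account. The base of the exponential was unknown even for randomly oriented random regular graphs, for which Gunderson and Nir [9] obtained $O(e^{\Delta/2})$.

### New results

Fix $\iota\in\{\pm1\}$. A *signing* of a graph assigns $b(u,v)\in\{\pm1\}$ to each ordered pair of adjacent vertices, with $b(v,u)=\iota\, b(u,v)$. For $\iota=-1$ this is an orientation, and for $\iota=1$ it is a 2-edge-colouring. In both cases, pushing a vertex negates the signs of its edges.

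**Theorem 1.** *For every $\Delta$ there is a signing $B$ of a complete graph on a set $\mathcal X$, with*
$$|\mathcal X|\le\bigl(1+O(\Delta^{-1/2000})\bigr)2^{\Delta/2-1},$$
*that has the following property. For every $G\in\mathcal G_\Delta$ and every signing $b$ of $G$, there are maps $\varphi:V(G)\to\mathcal X$ and $\sigma:V(G)\to\{\pm1\}$ such that every edge $uv$ satisfies*
$$\varphi(u)\ne\varphi(v),\qquad B(\varphi(u),\varphi(v))=\sigma(u)\sigma(v)b(u,v).$$

**Corollary 2.** *The following hold as $\Delta\to\infty$.*

1. *$\chi_o(\mathcal G_\Delta)=(1+o(1))2^{\Delta/2}$ and $\chi_p(\mathcal G_\Delta)=(1+o(1))2^{\Delta/2-1}$. The same holds for connected graphs, and for the analogous parameters of 2-edge-coloured and signed graphs.*
2. *If $G$ is any $\Delta$-regular graph on $n$ vertices with $n/2^\Delta\to\infty$, then almost every orientation of $G$ has oriented chromatic number $(1+o(1))2^{\Delta/2}$.*
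3. *The hypercube satisfies $0.8\cdot2^{\Delta/2}\le\chi_o(Q_\Delta)\le(1+o(1))2^{\Delta/2}$.*

*Proof.* For the upper bounds without pushing, use the target $\mathcal X\times\{\pm1\}$. Give the pair $((p,\sigma),(p',\sigma'))$ the sign $\sigma\sigma'B(p,p')$ when $p\ne p'$, and sign the other pairs arbitrarily.

The lower bounds come from the counting argument of [12]. The proportion of signings of a $\Delta$-regular graph that map to some target of order $k$ is at most $k^n2^{\binom k2-\Delta n/2}$. By the doubling construction above, pushing saves at most a factor of 2. The lower bound in (3) is due to Wood [15]. ∎

Part (3) answers, up to a factor $1.25+o(1)$, a question of Raspaud recorded in [15], where the gap was a factor of order $\Delta$. Taking $G=K_{\Delta+1}$ recovers Alon's theorem [1] that the smallest induced-universal graph, or tournament, for order $k$ has $(1+o(1))2^{(k-1)/2}$ vertices.

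The correct base of the exponential already follows from a much simpler result, which we prove first.

**Theorem 3.** *If $G$ has maximum degree at most $\Delta$ and maximum average degree at most $2k$, where $k\le\Delta$ is an integer, then $\chi_o(G)=O(\Delta^42^k)$.*

Logarithms and entropies are binary. Implied constants are absolute.

## 2. An exchange lemma

We call the vertices of the target *labels*. Each label $p$ has a *name* $w_p$ in a linearly ordered set $\mathcal N$ with $|\mathcal N|\le2^{\Delta+1}$, and determines a function $\lambda_p:\mathcal N\to\mathbb F_2$. The *linear rule* is
$$B(p,p')=(-1)^{\lambda_p(w_{p'})+\lambda_{p'}(w_p)},\qquad B(p',p)=\iota B(p,p')\qquad(w_p<w_{p'}).\tag{1}$$
Pairs of labels with equal names are signed arbitrarily.

**Lemma 4.** *There are maps $A_{k,r}:\mathcal N\to\mathbb F_2^k$, for $0\le k\le\Delta$ and $O(\Delta^2)$ values of a seed $r$, with the following property. For any $n\le\Delta$ distinct names $w_1,\dots,w_n$ and any subspace $Z\le\mathbb F_2^n$ of codimension at most $k$, some $r$ satisfies*
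$$Z+\{(\langle x,A_{k,r}(w_j)\rangle)_{j\le n}:x\in\mathbb F_2^k\}=\mathbb F_2^n .$$

*Proof.* Choose the maps uniformly at random. A given seed succeeds if $k$ uniform vectors span $\mathbb F_2^n/Z$. This has probability at least $\prod_{i\ge1}(1-2^{-i})>1/4$. There are $2^{O(\Delta^2)}$ choices of $k$, the names and $Z$, so a union bound applies. ∎

The case $Z=0$ is the familiar *retrieval* structure (compare [7]): $n$ bits indexed by distinct names can be stored in $n+O(\log\Delta)$ bits without storing the names. Allowing arbitrary $Z$ gives the next lemma.

**Lemma 5 (exchange).** *Let $G\in\mathcal G_\Delta$ have names $w_v$ that are distinct for vertices within distance 2. Let $E'\subseteq E(G)$, and let $E'(v)$ be the set of edges of $E'$ at $v$. Suppose that subspaces $U_v\le\mathbb F_2^{E'(v)}$ sum to $\mathbb F_2^{E'}$. If a vertex $v$ has $\dim U_v\le k\le\Delta$, then for some $r$ the sum is unchanged on replacing $U_v$ by*
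$$U_v^*=\{(\langle x,A_{k,r}(w_u)\rangle)_{uv\in E'(v)}:x\in\mathbb F_2^k\}.$$

*Proof.* Put $Z=\mathbb F_2^{E'(v)}\cap\sum_{u\ne v}U_u$. Then $Z+U_v=\mathbb F_2^{E'(v)}$, so $Z$ has codimension at most $k$. Lemma 4 gives $r$ with $Z+U_v^*=\mathbb F_2^{E'(v)}\supseteq U_v$. ∎

*Proof of Theorem 3.* Greedily assign names from $[\Delta^2+1]$, distinct within distance 2. By Hall's theorem, each edge can be assigned to one of its ends so that each vertex $v$ receives a set $E_v$ of at most $k$ edges.

Start with $U_v=\mathbb F_2^{E_v}$ and apply Lemma 5 at each vertex in turn. Use labels $(w,r,x)$ with $x\in\mathbb F_2^k$ and $\lambda=\langle x,A_{k,r}(\cdot)\rangle$. The new spaces sum to $\mathbb F_2^{E(G)}$, so the vectors $x$ can be chosen to make (1) produce any prescribed signing. ∎

## 3. Tools

We use the Chernoff, Hoeffding, Bernstein and bounded-differences inequalities, together with four standard results.

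* **Local lemma** [2]. Suppose each of finitely many events has probability at most $p$ and is mutually independent of all but $D$ others. If $ep(D+1)\le1$, then with positive probability none occurs.
* **Beck–Fiala rounding** [3]. Suppose each element of a finite set lies in at most $t$ of some given subsets. Then real weights on the elements can be rounded up or down to integers so that the weight of each subset changes by at most $t$.
* **Quadratic tails** [14, Theorem 9.23]. A nonzero polynomial $Z$ of degree at most 2 in independent uniform signs satisfies $\Pr(|Z|\ge t\|Z\|_2)\le e^{-t/e}$ for $t\ge2e$.
* **Matroid partition** [8]. Given matroids with rank functions $r_v$ on a common finite set, that set can be partitioned into parts independent in the respective matroids if and only if $|F|\le\sum_vr_v(F)$ for every subset $F$.

The next two lemmas adapt Newman's sampling argument [13] and the rejection sampling of Harsha, Jain, McAllester and Radhakrishnan [10].

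**Lemma 6.** *Let $\Omega$ be a probability space, let $\mathcal F$ be a finite family of measurable functions $\Omega^n\to[0,1]$, and let $0<\eta<1$. There is a list of $M=\lceil2n^2\eta^{-2}\log(2|\mathcal F|)\rceil$ points of $\Omega$ such that drawing the $n$ coordinates independently and uniformly from the list increases the mean of each $F\in\mathcal F$ by at most $\eta$.*

*Proof.* Sample the list independently from $\Omega$. Some index is drawn twice with probability at most $n^2/M\le\eta/2$, so the new mean has expectation at most $\mathbb EF+\eta/2$. Changing one point of the list changes the new mean by at most $n/M$. It therefore exceeds its expectation by $\eta/2$ with probability at most $\exp(-\eta^2M/(2n^2))<1/|\mathcal F|$. ∎

**Lemma 7.** *Let $\nu$ be a distribution on a finite set, and let $\Phi\le2^\Delta$ be a probability density relative to $\nu$. Given independent samples $g^1,g^2,\dots$ from $\nu$ and additional coins, one can select an index $J$ such that $g^J$ has law $\Phi\nu$ and*
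$$\mathbb E\bigl[J/\max(1,\Phi(g^J))\bigr]\le2(\Delta+1).$$

*Proof.* Give $g$ the level $\lceil\log\max(1,\Phi(g))\rceil\in\{0,\dots,\Delta\}$. Choose a level $k$ with its probability $p_k$ under $\Phi\nu$. Scan the samples, accepting a sample $g$ of level $k$ with probability $2^{-k}\Phi(g)$ and rejecting samples of other levels. The first accepted sample has the required law. Its index satisfies $\mathbb E[J\mid k]=2^k/p_k$, so $\mathbb E[J2^{-k}]\le\Delta+1$. ∎

## 4. Set-up for Theorem 1

### 4.1 Plan and parameters

Each vertex can afford half a bit per incident edge, counting its push as one bit. The proof of Theorem 3 wastes bits on names and seeds. We will distinguish two kinds of vertices.

*Ordinary* vertices have no seeds, and their names themselves encode signs of edges (Section 5). *Flexible* vertices may waste bits, because they will be responsible for slightly fewer edges. Section 6 balances the responsibilities and applies the exchange lemma at the flexible vertices.

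Assume that $\Delta$ is large. Every graph in $\mathcal G_\Delta$ is a subgraph of a finite $\Delta$-regular graph, so assume that $G$ is $\Delta$-regular. All tables and lists used to define the target will be independent of $G$ and $b$.

Set
$$L=\lfloor\Delta^{1/1000}\rfloor,\quad \varepsilon=L^{-2},\quad a=L^2,\quad q=L^4,\quad d=L^7,\quad \zeta=\frac1{Ld},$$
$$R=L^{22},\qquad\Lambda=L^{23},\qquad T=L^{50},\qquad m=\lfloor\Delta/2-11a\rfloor .$$
Let $K$ be the least integer for which $\ell:=\log(4K\Delta^6)$ satisfies
$$\ell+m\ge\Delta/2+L^{-1/2}.\tag{2}$$
Then $\ell=11a+O(1)$ and $K\ge2^{10a}$. Ordinary vertices will take their names from
$$\mathcal C=[K]\times[\Delta^6]\times\{\pm1\}.$$
By the minimality of $K$,
$$|\mathcal C|\,2^m=2^{\ell+m-1}=\bigl(1+O(L^{-1/2})\bigr)2^{\Delta/2-1}.\tag{3}$$
Finally, put $\rho_0=a/d$ and $\rho=(2\ell-a)/(qd)$. Note that $\rho$, $\ell^2/d^2$ and $\ell L^4/d^2$ are all $O(\zeta)$.

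### 4.2 Relays, hubs and twins

Give every vertex a *tag* $t_v\in[\Delta^5]$, distinct for vertices within distance 4. Let $P$ be the adjacency matrix of $G$ divided by $\Delta$. Write $d_A(v)=|N(v)\cap A|$.

Choose disjoint sets $S$ of *relays* and $H$ of *hubs* such that, for all $u,v$,
$$|d_S(v)-\varepsilon\Delta|\le L\sqrt\Delta,\qquad |d_H(v)-d|\le L^4,\qquad |W(u,v)-\varepsilon^2\Delta^3P^3(u,v)|\le L\Delta^{3/2}.\tag{4}$$
Here $W(u,v)$ counts the walks $u,s,s',v$ with $s,s'\in S$.

To obtain these sets, independently make each vertex a relay with probability $\varepsilon$, a hub with probability $d/\Delta$, and otherwise neither. The count $W(u,v)$ depends on at most $2\Delta$ choices, each of which affects it by at most $2\Delta$. Thus each condition fails with probability $e^{-\Omega(L)}$. Only pairs within distance 3 matter, so the dependency degree is $\Delta^{O(1)}$ and the local lemma applies.

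For $v\notin S\cup H$, define $\beta_v:H\to\{0,\pm1\}$ by $\beta_v(s)=b(s,v)$ if $s$ is adjacent to $v$, and $\beta_v(s)=0$ otherwise. Call $u,v$ *similar* if $\beta_u$ differs from $\beta_v$ or from $-\beta_v$ in at most $L^6$ places.

Take a maximal collection of disjoint similar pairs. Its vertices are the *twins*, and they form a set $Y$. By pushing one member of a pair when necessary, assume that $\beta_u$ and $\beta_v$ differ in at most $L^6$ places for each pair $\{u,v\}$.

The vertices in $S\cup H\cup Y$ are *flexible*. The remaining vertices are *ordinary* and form a set $O$. No two ordinary vertices are similar.

### 4.3 Averaging through the relays

For $\mu:V(G)\to\mathbb R$, put
$$\mathcal E(\mu)=\sum_{uv\in E(G)}(\mu(u)-\mu(v))^2=\Delta\langle\mu,(I-P)\mu\rangle .$$

**Lemma 8.** *There is a family of paths with nonnegative weights, using only edges that meet $S$, with the following properties. Paths of length zero are allowed, and $\mu_x(y)$ denotes the total weight of paths from $y$ to $x$.*

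1. *Each $\mu_x(y)$ is a multiple of $\Delta^{-5}$ and is at most $3/\Delta$. Also $\sum_y\mu_x(y)\le3$ and $|\sum_x\mu_x(y)-1|\le\Delta^{-4}$.*
2. *The paths using any given edge have total weight at most $\Delta^{-0.9}$.*
3. *$\mathcal E(\mu_x)=O(1/T)$ for every $x$.*

*Proof.* By (4), the symmetric matrix $W$ has row sums $\varepsilon^2\Delta^3(1+O(L^3\Delta^{-1/2}))$. Normalise its rows to obtain a stochastic matrix $Q$. Every entry of $Q-P^3$ is $O(L^5\Delta^{-3/2})$, so all entries of $Q^t$ are at most $2/\Delta$ for $t\ge1$. Since $Q$ is reversible with respect to the row sums of $W$, every column sum of $Q^t$ is at most 2.

Let $\bar\mu_x$ be column $x$ of $\frac1T\sum_{t=1}^TQ^t$. Then $\|\bar\mu_x\|_1\le2$, and telescoping gives $\|(I-Q)\bar\mu_x\|_\infty\le2/(T\Delta)$. Hence
$$\|(I-P^3)\bar\mu_x\|_\infty=O(1/(T\Delta)).$$
Since $1-z\le\frac43(1-z^3)$ on $[-1,1]$, the spectral theorem gives
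$$\mathcal E(\bar\mu_x)\le\tfrac43\Delta\langle\bar\mu_x,(I-P^3)\bar\mu_x\rangle=O(1/T).$$

From each vertex $y$, run a uniformly random number $t\in[T]$ of steps of $Q$. Realise a step from $u$ as a uniformly chosen walk $u,s,s',v$ with $s,s'\in S$. Shorten the resulting walk to a path, and weight paths by their probabilities. The weight from $y$ to $x$ is $\bar\mu_x(y)$.

Before each step, the total mass at any vertex is at most 2. Each three-edge walk is chosen with probability at most $2/(\varepsilon^2\Delta^3)$, and an edge lies in at most $6\Delta^2$ such walks. Thus each edge carries weight at most $24T/(\varepsilon^2\Delta)=o(\Delta^{-0.9})$.

Now round the weights to multiples of $\Delta^{-5}$ by Beck–Fiala. Use the sets of paths with a given start, a given end, a given start and end, or a given edge. Each path lies in at most $3T+3$ of these sets, so each total changes by at most $\Delta^{-4}$. This gives properties 1 and 2. Finally, $\|\mu_x-\bar\mu_x\|_2^2\le5\Delta^{-4}$, so $\mathcal E(\mu_x-\bar\mu_x)\le10\Delta^{-3}$. Property 3 follows. ∎

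## 5. Names that encode edges

Every ordinary vertex will receive a name and a push, together worth $\ell$ bits. About $2\ell$ of its edges to hubs will then be readable from names alone. The hubs will pay $\ell$ further bits per ordinary vertex, so almost nothing is lost.

### 5.1 Disjoint sets of candidate names

Consider a table $\gamma:[\Delta^5]\times[K]\to\{0,\pm1\}$. For $v\in O$ and $i\in[K]$, let $a_v(i)$ be the number of hub neighbours $s$ of $v$ with $\gamma(t_s,i)\ne0$. Say that $i$ *fits $v$ with sign $\sigma$* if
$$\gamma(t_s,i)\in\{0,\sigma b(s,v)\}\quad\text{for all }s\in N(v)\cap H.$$
Call $i$ *good for $v$* if it fits $v$, satisfies $1\le a_v(i)\le2a$, and fits no other ordinary vertex within distance 2 of $v$.

Let $C_v\subseteq\mathcal C$ consist of the names $c=(i,z,\tau)$ with $i$ good for $v$. For $c\in C_v$, let $\sigma_v(c)$ be the unique sign with which $i$ fits $v$. The sets $C_v$ of vertices within distance 2 have no first coordinate in common.

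Let $\pi_v$ be the distribution on $C_v$ proportional to $2^{a_v(i)}$. Under $\pi_v$, the three coordinates are independent, and $z$ and $\tau$ are uniform. We write $\mathsf H$ for entropy.

**Lemma 9.** *There is a table $\gamma$, depending only on $\Delta$, such that every ordinary vertex $v$ has $C_v\neq\emptyset$ and*
$$\mathsf H(\pi_v)=\ell-a+O(1/L),\qquad \Pr_{\pi_v}\bigl(\gamma(t_s,i)\ne0\bigr)=\rho_0+O(e^{-L/7})\quad(s\in N(v)\cap H).$$

*Proof.* Choose the entries independently, equal to each of $\pm1$ with probability $\rho_0/2$. Put $\delta=e^{-L/7}$. Fix $v,i,\sigma$, and tilt the law of the table by the density
$$\prod_{s\in N(v)\cap H}\bigl(1+\sigma b(s,v)\gamma(t_s,i)\bigr)=2^{a_v(i)}\,\mathbf 1[i\text{ fits }v\text{ with sign }\sigma].$$
The entries remain independent, and each is still nonzero with probability $\rho_0$. Under the tilted law, $i$ always fits $v$, and $1\le a_v(i)\le2a$ fails with probability $e^{-\Omega(a)}$.

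Let $u\neq v$ be ordinary and within distance 2 of $v$, and let $\sigma'$ be a sign. Since $u$ and $v$ are not similar, (4) gives at least $(L^6-2L^4)/2\ge L^6/3$ hubs $s\in N(u)$ with $\sigma'\beta_u(s)\ne\sigma\beta_v(s)$. The hubs in $N(u)\cup N(v)$ have distinct tags. So each such $s$ independently prevents $i$ from fitting $u$ with sign $\sigma'$, with probability at least $\rho_0/2$. The probability that none does so is at most $e^{-L/6}$.

Thus $i$ is good with tilted probability $1-O(\delta)$. Put $\theta_i=2^{a_v(i)}\mathbf 1[i\text{ good for }v]$. Summing over the two signs $\sigma$ gives, under the original law,
$$\mathbb E\theta_i=2+O(\delta),\qquad \mathbb E\bigl[\theta_i\mathbf 1[\gamma(t_s,i)\neq0]\bigr]=2\rho_0+O(\delta).$$
These variables are independent for different $i$ and are at most $2^{2a}$. As $K\ge2^{10a}$, each average over $i$ is within $\delta$ of its mean, except with probability $\exp(-2^a)$.

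The averages are determined by the table and by the tags and signs on the hub edges of at most $\Delta^2+1$ vertices. There are only $2^{\Delta^{O(1)}}$ possibilities for the latter data, so one table works for all of them. The probability estimate follows, and
$$\mathsf H(\pi_v)=\log\Bigl(2\Delta^6\sum_i\theta_i\Bigr)-\mathbb E_{\pi_v}a_v=\ell-\rho_0d_H(v)+O(d\delta)=\ell-a+O(1/L).\qquad∎$$

### 5.2 The hubs select the names

Form a multigraph on $H$ with one edge $ss'$ for each path $s,v,s'$ with $v\in O$. Its degrees are at most $2d\Delta$. Colour it with $L^{18}$ colours, minimising the number of monochromatic edges. Each hub then lies on at most $2d\Delta/L^{18}$ monochromatic edges.

An edge $sv$ of $G$, with $s\in H$ and $v\in O$, *clashes* if $v$ has another hub neighbour of the same colour as $s$. Each hub has $O(\zeta\Delta/\ell)$ clashing edges. Let $N^*(s)$ be the set of ordinary neighbours joined to $s$ by non-clashing edges. For $c\in C_v$, put $b_{sv}(c)=\sigma_v(c)b(s,v)$.

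Let $\nu$ be the law of a function $g:\mathcal C\to\{0,\pm1\}$ with independent values, equal to each of $\pm1$ with probability $\rho/2$. Give every hub an independent *tape*, consisting of $q$ infinite sequences of independent samples from $\nu$. Discarding a null set, assume that every function occurs infinitely often in each sequence. Every vertex also has private coins.

Each ordinary vertex maintains a distribution $p_v$, initially $\pi_v$. There are $q$ epochs. Each epoch has one round for each colour, giving $R$ rounds in all. In its round of epoch $h$, hub $s$ forms
$$\Phi(g)=\prod_{v\in N^*(s)}\Phi_v(g),\qquad \Phi_v(g)=\sum_{c\in C_v}p_v(c)\bigl(1+b_{sv}(c)g(c)\bigr).$$
The sets $C_v$ in this product are disjoint, so $\Phi$ is a probability density relative to $\nu$. Also $\Phi\le2^\Delta$.

The hub applies Lemma 7 to its $h$-th sequence, selecting a function $g_{s,h}$ at index $J_{s,h}$. Each $v\in N^*(s)$ then updates
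$$p_v(c)\leftarrow p_v(c)\bigl(1+b_{sv}(c)g_{s,h}(c)\bigr)/\Phi_v(g_{s,h}).$$
No vertex is updated twice in one round.

After the last round, each $v\in O$ samples its name $c_v=(i_v,z_v,\tau_v)$ from $p_v$. It is pushed if $\sigma_v(c_v)=-1$. No further vertices will be pushed.

The normalising factors telescope, so the joint law of the names and selected functions is
$$\prod_{v\in O}\pi_v(c_v)\ \prod_{s,h}\Bigl[\nu(g_{s,h})\prod_{v\in N^*(s)}\bigl(1+b_{sv}(c_v)g_{s,h}(c_v)\bigr)\Bigr].\tag{5}$$
Define the *record* of $v$ to be $c_v$ together with the restrictions to $C_v$ of the functions $g_{s,h}$ with $v\in N^*(s)$. By (5) and disjointness, the records of distinct vertices are independent, and $c_v$ has law $\pi_v$.

Call a hub–ordinary edge $sv$ *decided* if it clashes, or if one of
$$\gamma(t_s,i_v),\ g_{s,1}(c_v),\ \dots,\ g_{s,q}(c_v)\tag{6}$$
is nonzero. On a non-clashing edge, every nonzero entry of (6) equals the sign $b_{sv}(c_v)$ of the edge after pushing. This holds whatever the tapes are, since an update gives weight zero to inconsistent names.

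For a non-clashing edge and given $c_v$, the last $q$ entries of (6) are independently nonzero with probability $\rho$. Since $\rho_0+q\rho=2\ell/d$, Lemma 9 shows that every hub–ordinary edge satisfies
$$\Pr(sv\text{ is decided})\ge2\ell/d-O(\zeta).\tag{7}$$

Let $\kappa_{s,v,h}=\log\Phi_v(g_{s,h})$, evaluated when $g_{s,h}$ is selected.

**Lemma 10.** *For $v\in N^*(s)$ we have $\mathbb E\kappa_{s,v,h}\ge0$, $\mathbb E2^{|\kappa_{s,v,h}|}\le3$, and*
$$\sum_{h=1}^q\mathbb E\kappa_{s,v,h}\le\ell/d+O(\zeta).$$

*Proof.* Given the past, the restriction of $g_{s,h}$ to $C_v$ has density $\Phi_v\le2$. Thus $\mathbb E\kappa$ is an average of relative entropies and is nonnegative. Also $2^\kappa\le2$ and $\mathbb E2^{-\kappa}\le1$.

Let $y_1,y_2,\dots$ be the functions $b_{sv}(\cdot)g_{s,h}(\cdot)$ on $C_v$, over all hubs that update $v$, in chronological order. By (5), given $c=c_v$ they are independent, each with density $1+y(c)$ relative to the restriction of $\nu$. Extend the sequence indefinitely with this conditional law.

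Let $\bar\kappa(j)\ge0$ be the expected logarithm of the density of $y_j$ given $y_{<j}$. For the actual updates, this is the corresponding $\mathbb E\kappa$. Since $\mathbb E\log(1+y_j(c))=\rho$, in terms of mutual information we have
$$\bar\kappa(j)=\rho-\mathsf I(c;y_j\mid y_{<j}).$$
The information term equals $\mathsf H(y_j\mid y_{<j})-\mathsf H(y_j\mid c)$, which is nonincreasing in $j$ by exchangeability. So $\bar\kappa$ is nondecreasing.

Put $d^+=d+L^4$ and $n=(q+1)d^+$. An update in epoch $h$ has position at most $hd^+$. Monotonicity and the chain rule give
$$\sum_h\mathbb E\kappa_{s,v,h}\le\sum_{h=1}^q\bar\kappa(hd^+)\le\frac1{d^+}\sum_{j=1}^n\bar\kappa(j)=\rho(q+1)-\frac{\mathsf H(\pi_v)-\mathsf H(c\mid y_{\le n})}{d^+}.\tag{8}$$

To bound the last entropy, let $\Pi(c')=\prod_{j\le n}(1+y_j(c'))$. Given $c$, each $\Pi(c')$ with $c'\ne c$ has mean 1 and is independent of $\Pi(c)$. Also $\mathbb E[1/\Pi(c)\mid c]=(1-\rho/2)^n$. Therefore
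$$\mathsf H(c\mid y_{\le n})=\mathbb E\log\Bigl(1+\frac{\sum_{c'\ne c}\pi_v(c')\Pi(c')}{\pi_v(c)\Pi(c)}\Bigr)\le2|\mathcal C|e^{-\rho n/2}\le2^\ell e^{-\ell+a/2}\le e^{-\ell/4}.$$
By Lemma 9, the right side of (8) is $(2\ell-a)/d-(\ell-a)/d+O(\zeta)$, as required. ∎

### 5.3 Three requirements

An edge $uv$ within $O$ is *owned* by $v$ if $\tau_u\tau_v\operatorname{sgn}(i_v-i_u)=1$. Since $i_u\ne i_v$, exactly one end owns it. For $v\in O$, let $\operatorname{own}(v)$ count the edges it owns, and let $D_v$ count its decided edges. Define
$$f_1(v)=\operatorname{own}(v)-\tfrac12d_O(v),\qquad f_2(v)=\tfrac12(\mathbb ED_v-D_v),\qquad f=f_1+f_2 .$$
The expectation always refers to (5). Extend these functions by zero outside $O$. Note that $|f_2|\le d$.

Fix a table $\alpha:[K]\times[\Delta^6]\to\mathbb F_2^m$ with two properties:

* No nonempty set of at most $\sqrt\Delta$ entries sums to zero.
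* For every $i$ and every nonzero $x\in\mathbb F_2^m$, we have $|\mathbb E_z(-1)^{\langle x,\alpha(i,z)\rangle}|\le\Delta^{-2}$, where $z$ is uniform.

A random table fails these with probability at most $2^{\ell(\sqrt\Delta+1)-m}+2K2^me^{-\Delta^2/2}<1$.

We impose the following requirements, with suitable absolute constants.

**(R1)** Each hub $s$ has $\sum_h\log J_{s,h}\le d_O(s)\ell/d+O(\zeta\Delta)$, and has at least $2d_O(s)\ell/d-O(\zeta\Delta)$ decided edges to $O$.

**(R2)** Each $v\in O$ has $|f_1(v)|\le\Delta^{0.55}$, and the vectors $\alpha(i_u,z_u)$, over the edges $uv$ owned by $v$, are linearly independent.

**(R3)** Each vertex $x$ has $\langle\mu_x,f\rangle\le1/L$.

**Lemma 11.** *Each requirement fails at a given vertex with probability at most $e^{-\Lambda}$.*

*Proof.* (R1). For fixed $s$ and $h$, the variables $\kappa_{s,v,h}$ belong to different records and are independent. By Lemma 10 and Bernstein's inequality, their sum exceeds its mean by $\Delta^{0.6}$ with probability $\exp(-\Omega(\Delta^{0.2}))$. By Lemma 7 and Markov's inequality,
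$$\log J_{s,h}\le\max\Bigl(0,\sum_v\kappa_{s,v,h}\Bigr)+\Delta^{0.6}$$
except with probability $O(\Delta2^{-\Delta^{0.6}})$. Sum over $h$, using Lemma 10 and $q\Delta^{0.6}\le\zeta\Delta$. The bound on decided edges follows from (7), independence of records and Hoeffding's inequality.

(R2). Given all $i_u$ and $\tau_v$, the variable $2f_1(v)$ is a sum of at most $\Delta$ independent uniform signs. So the bound on $f_1(v)$ fails with probability $\exp(-\Omega(\Delta^{0.1}))$. When that bound holds, (4) gives $\operatorname{own}(v)\le m-\Delta^{0.9}$, because $v$ has about $\varepsilon\Delta$ relay neighbours.

Now condition on all $i_u$ and $\tau_u$. A nonempty set of $j\le\sqrt\Delta$ of the vectors cannot sum to zero. For larger $j$, Fourier inversion bounds this probability by $2^{-m}+\Delta^{-2j}$. Hence the probability of a linear dependence is at most
$$2^{-\Delta^{0.9}}+\sum_{j>\sqrt\Delta}\Delta^{-j}.$$

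(R3). Given all $i_u$,
$$\langle\mu_x,f_1\rangle=\tfrac12\sum_{uv\in E(G[O])}(\mu_x(v)-\mu_x(u))\operatorname{sgn}(i_v-i_u)\,\tau_u\tau_v$$
is a quadratic polynomial in independent uniform signs. By Lemma 8, its 2-norm is $O(T^{-1/2})=O(L^{-25})$. It therefore exceeds $1/(2L)$ with probability $\exp(-\Omega(L^{24}))$.

The variables $f_2(v)$ are independent and have mean zero, and $\|\mu_x\|_2^2\le9/\Delta$. By Hoeffding's inequality, $\langle\mu_x,f_2\rangle$ exceeds $1/(2L)$ with probability $\exp(-\Omega(\zeta^2\Delta))$. ∎

**Lemma 12.** *There is a list of $2^{O(\Lambda)}$ tapes, independent of $G$ and $b$, such that some execution using only tapes from the list satisfies (R1)–(R3) everywhere.*

*Proof.* Put $n=\Delta^{4R}$. Information travels distance at most 2 in each round. By Lemma 8, each $\mu_x$ has support of size at most $3\Delta^5$, and each vertex belongs to at most $2\Delta^5$ supports.

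Thus each requirement is determined by the data within distance $3R$ of at most $3\Delta^5$ vertices. It involves the tapes and coins of at most $n$ vertices, and each vertex is involved in at most $n$ requirements.

Average over the private coins. The failure probability of a requirement becomes a function of at most $n$ tapes. This function is specified by a rooted signed graph on at most $n$ vertices, together with their roles, tags, colours and values of $\mu_x$. Over all $G$ and $b$, there are at most $2^{n^3}$ such functions.

Apply Lemma 6 to this family with $\eta=e^{-\Lambda}$. Since $\log n=o(\Lambda)$, the list has size $2^{O(\Lambda)}$. When hubs draw their tapes independently from the list, each requirement fails with probability at most $2e^{-\Lambda}$. The dependency degree is at most $n^2$, so the local lemma applies. ∎

Fix such an execution.

### 5.4 Names of flexible vertices

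The name of a flexible vertex is a bit string recording its role and tag. It also has an $O(\log\Delta)$-bit field $j_v$, to be chosen in Lemma 13. Variable-length fields are preceded by their lengths. Twins and hubs store the following additional information.

A **twin** $v$ with partner $u$ stores $t_u$. It also stores the pairs $(t_s,b(s,v))$ for its hub neighbours $s$ with $\beta_v(s)\ne\beta_u(s)$. Its name has $O(L^6\log\Delta)=o(d)$ bits.

A **hub** $s$ stores three things:

* its tape number and the indices $J_{s,h}$;
* the pairs $(c_v,b_{sv}(c_v))$ for its clashing edges;
* a retrieval structure giving the common sign for each twin pair $\{u,v\}$ with $\beta_u(s)=\beta_v(s)\ne0$, indexed by $\min(t_u,t_v)$.

These retrieval keys are distinct. By Lemma 4, applied to the set of tags, the last item takes at most $d_Y(s)/2+O(\log\Delta)$ bits.

Declare all hub–twin edges to be decided too. The sign of a hub–twin edge is read from the twin's list if the hub's tag appears there, and from the retrieval structure otherwise. For a hub–ordinary edge, first consult the hub's list of clashes, and then use the first nonzero entry of (6), if there is one. All other edges are undecided.

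This is a fixed rule that uses only the two names. It tells whether an edge is decided, and gives the correct sign if so. Names are distinct within distance 2.

Let $D_v$ now count the decided edges at any vertex $v$. Let $\operatorname{len}(v)$ be the length of the name for flexible $v$, and put $\operatorname{len}(v)=\ell$ for ordinary $v$. By (4), (7) and (R1),
$$\operatorname{len}(v)-\tfrac12D_v\le
\begin{cases}
f_2(v)+O(1/L)&v\in O,\\
-d/3&v\in Y,\\
O(\zeta\Delta)&v\in H,\\
O(\log\Delta)&v\in S.
\end{cases}\tag{9}$$

## 6. Encoding the remaining edges

### 6.1 Balancing

Call an edge *free* if it is undecided and has a flexible end. Every edge meeting $S$ is free. Split each free edge into two *shares*, one for each end, with sum 1. Define
$$\operatorname{load}(v)=\operatorname{len}(v)+\operatorname{own}(v)+(\text{sum of the shares of }v),$$
where $\operatorname{own}(v)=0$ for flexible $v$.

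Start with all shares equal to $1/2$. Then
$$\operatorname{load}(v)-\Delta/2=\operatorname{len}(v)-\tfrac12D_v+f_1(v).$$
Transfer load along free edges, by changing shares, in three steps.

1. For each path of Lemma 8, from $y$ to $x$ and of weight $\omega$, move the signed amount $\omega f(y)$ from $y$ to $x$. By (R3), the change in the load of $x$ is at most $-f(x)+2/L$. Since $|f|\le2\Delta^{0.55}$, each share changes by at most $2\Delta^{-0.35}$.
2. Each hub passes $C\zeta/\varepsilon$ to each neighbouring relay. A hub sheds at least $C\zeta\Delta/2$, and a relay receives at most $2dC\zeta/\varepsilon=2CL$.
3. Each relay passes $C'L/\Delta$ to each neighbour outside $S$. A relay sheds at least $C'L/2$, and any other vertex receives at most $2C'/L$.

Choose the constant $C$ large, and then $C'$ large. All shares stay in $[0.49,0.51]$. By (9) and (2),
$$\operatorname{load}(v)\le\Delta/2-2L\quad(v\notin O),\qquad \operatorname{load}(v)\le\Delta/2+O(1/L)\le\ell+m\quad(v\in O).\tag{10}$$

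For flexible $v$, let $k_v$ be the sum of its shares, rounded up. For ordinary $v$, let $k_v=m-\operatorname{own}(v)$. In both cases, the shares of $v$ sum to at most $k_v$.

### 6.2 Assigning the free edges

For $v\in O$, let $Z_v\le\mathbb F_2^m$ be the span of the vectors in (R2). It has codimension $k_v$. The number $n_v=\Delta-d_O(v)-D_v$ of free edges at $v$ satisfies
$$n_v\ge\Delta^{0.9},\qquad k_v=n_v/2+O(\Delta^{0.55}).$$

**Lemma 13.** *There is a list of $\Delta^{O(1)}$ vectors $\alpha'_j\in\mathbb F_2^m$, depending only on $\Delta$, for which the fields $j_u$ of the flexible vertices can be chosen as follows. For every $v\in O$ and every set $F$ of free edges at $v$, the vectors $\alpha'_{j_u}$ with $uv\in F$ have rank at least $\min(k_v,0.51|F|)$ modulo $Z_v$.*

*Proof.* Fix $v$, and write $k=k_v$ and $n=n_v$. First let the $n$ vectors be independent and uniform. Failure gives a set of more than $r/0.51$ vectors having rank $r<k$ in the quotient.

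Suppose $r\le k-\sqrt\Delta$. Then $t=\lfloor r/2\rfloor+1$ of the vectors lie in the span of $r$ others. For each such $r$, this has probability at most
$$n^{r+t}2^{-t\sqrt\Delta}\le(n^32^{-\sqrt\Delta})^t.$$

Suppose instead that $r>k-\sqrt\Delta$. Then some hyperplane of the quotient contains at least $0.97n$ of the vectors. By Hoeffding's inequality, this has probability at most
$$2^k\exp(-2\cdot0.47^2\,n)=e^{-\Omega(n)}.$$

The total failure probability is therefore less than $\Delta^{-3}$. The failure event is specified by $n_v$ and $Z_v$, for which there are $2^{O(\Delta^2)}$ possibilities. Lemma 6 gives a list of size $\Delta^{O(1)}$ for which each failure probability is at most $2\Delta^{-3}$. Choose the fields $j_u$ independently and uniformly. The dependency degree is at most $\Delta^2$, so the local lemma applies. ∎

For each vertex $v$, define a matroid on the free edges, with rank function $r_v$. Edges not at $v$ are loops. For flexible $v$, a set of edges at $v$ is independent if it has size at most $k_v$. For ordinary $v$, the edge $uv$ is represented by $\alpha'_{j_u}$ modulo $Z_v$.

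For any set $F$ of free edges, $r_v(F)$ is at least the sum of the shares of $v$ in $F$. For ordinary $v$, this follows from Lemma 13 because every share is at most $0.51$. Hence $\sum_vr_v(F)\ge|F|$. The matroid partition theorem divides the free edges into sets $E_v$, each independent in the matroid of $v$.

### 6.3 The labels

Let $\mathcal N$ consist of $\mathcal C$ and the bit strings of length at most $\Delta/2$. There are two kinds of label.

An **ordinary label** is a pair $(c,x)\in\mathcal C\times\mathbb F_2^m$. Its function is
$$\lambda(w)=\begin{cases}
\langle x,\alpha(i,z)\rangle&\text{if }w=(i,z,\tau)\in\mathcal C\text{ and the ownership rule assigns the pair to }c,\\
\langle x,\alpha'_j\rangle&\text{if }w\text{ is a flexible name with field }j,\\
0&\text{otherwise.}
\end{cases}$$

A **flexible label** is a string of at most $\Delta/2-L$ bits. It encodes a flexible name, an integer $k$, a seed $r$ and a vector $x\in\mathbb F_2^k$. Its function is $\lambda(w)=\langle x,A_{k,r}(w)\rangle$.

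Let $\mathcal X$ be the set of all these labels. Define $B$ by the rule of Section 5.4 when that rule decides the pair of names, and by the linear rule (1) otherwise. This target does not depend on $G$ or $b$. By (3),
$$|\mathcal X|\le|\mathcal C|2^m+2^{\Delta/2-L+1}=\bigl(1+O(\Delta^{-1/2000})\bigr)2^{\Delta/2-1}.$$

It remains to label $G$. Let $E'$ be the set of undecided edges. It consists of the edges within $O$ and the free edges. For ordinary $v$, let $U_v$ be the space of vectors $(\lambda(w_u))_{uv\in E'}$ obtained from the labels $(c_v,x)$ as $x$ varies. For flexible $v$, start with $U_v=\mathbb F_2^{E_v}$.

These spaces sum to $\mathbb F_2^{E'}$. Indeed, by (R2) and the independence of $E_v$ modulo $Z_v$, an ordinary vertex can prescribe arbitrary values on its owned edges and on $E_v$. No other ordinary vertex affects those edges. The flexible vertices can then correct all remaining coordinates.

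Apply Lemma 5 at each flexible vertex in turn, with $k=k_v$. The resulting spaces still sum to $\mathbb F_2^{E'}$. We can therefore choose the vectors $x$ so that (1) gives every undecided edge its sign after pushing. The decided edges already have their correct signs, and adjacent vertices have distinct names.

Finally, by (10), the label of a flexible vertex has length
$$\operatorname{len}(v)+k_v+O(\log\Delta)\le\Delta/2-2L+O(\log\Delta)\le\Delta/2-L,$$
so it belongs to $\mathcal X$. This proves Theorem 1. ∎

The exponent $1/2000$ has not been optimised. The argument is asymptotic and does not address small degrees, such as Sopena's conjecture on connected cubic graphs.
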